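\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Ac}{\mathcal A}\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}\newcommand{\Gc}{\mathcal G}
\newcommand{\Ic}{\mathcal I}\newcommand{\Pc}{\mathcal P}
\newcommand{\Uc}{\mathcal U}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\innp}[2]{\left\langle #1,#2\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\stepp}{\par\smallskip\noindent$\bullet$\quad}

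\begin{document}

\title{Maximal eigenfunction growth with few closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed Riemannian manifolds whose Laplace eigenfunctions saturate
H\"ormander's $L^\infty$ bound. Sogge, Toth and Zelditch conjectured that on such
a manifold a set of positive measure of closed geodesics passes through some
point. This is known for real analytic surfaces. We prove that it fails in all the
other cases: there are explicit analytic counterexamples in every dimension
$n\geq3$, and smooth ones on every closed surface. We also show that an analytic
surface which saturates the bound need not be a surface of revolution.
\end{abstract}

\maketitle

\section{Statement of the results}

On a closed connected Riemannian manifold $(M,g)$ of dimension $n\geq2$ we look at
the solutions of
\[
(-\Delta_g-\lambda^2)u=0,\qquad \nr u_{L^2(M)}=1,
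\]
for large $\lambda$. If $(u_j)$ is an orthonormal basis of such solutions, with
frequencies $\lambda_j$, then by \cite{hormander}
\begin{equation}\label{cluster}
\forall z\in M,\ \forall l\geq0,\qquad
\sum_{l\leq\lambda_j\leq l+1}\abs{u_j(z)}^2\leq C(1+l)^{n-1}.
\end{equation}
In particular $\nr u_{L^\infty}=O(\lambda^{\frac{n-1}2})$. One says that $(M,g)$
has \emph{maximal eigenfunction growth} if
$\nr u_{L^\infty}\geq c\lambda^{\frac{n-1}2}$ for some $c>0$ and some sequence of
normalized eigenfunctions with $\lambda\to\infty$. The model is the round sphere
with its zonal harmonics. We are interested in what this property says about the
geodesic flow.

Necessary conditions have been sharpened step by step. Sogge and Zelditch
\cite{sz02} proved that there is a point $z$ at which the directions of geodesic
loops have positive measure. Sogge, Toth and Zelditch \cite{stz} replaced loops by
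recurrent loops. For an analytic metric, all the geodesics issued from some point
come back at the same time, and the first return map preserves an $L^1$ density
\cite{sz16a}. Versions in terms of semiclassical measures are given in
\cite{galkowski,cg}, and the case of ellipsoids is examined in \cite{gz}.

None of these conditions asks the loops to close up smoothly. Let
$\Cc_z\subset S_zM$ be the set of initial directions of (smoothly) closed
geodesics through $z$, and let $\abs{\Cc_z}$ be its measure in the unit sphere
$S_zM$.

\begin{conjecture}[{\cite[p.~152]{stz}}]
If $(M,g)$ has maximal eigenfunction growth, then $\abs{\Cc_z}>0$ for some
$z\in M$.
\end{conjecture}

This was proved for real analytic surfaces in \cite{sz16b}, by showing that a
first return map with an invariant $L^1$ density is periodic. Two questions are
raised there. One is whether this extends to higher dimensions. The other is
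whether an analytic surface with maximal eigenfunction growth has to be a surface
of revolution. We show that the conjecture fails as soon as one drops either the
assumption $n=2$ or the analyticity, and that the answer to both questions is no.

Let us first describe the example for $n\geq3$. We write
$\R^{n+1}=\R^d\times\C^k$, with $d=2$ if $n$ is odd and $d=3$ if $n$ is even, so
that $k\geq1$. Points of $S^n$ are denoted by $(x,\zeta)$, where $x=(x_0,x_1,x_2)$
and $x_2=0$ if $d=2$. The circle acts by
$e^{is}\cdot(x,\zeta)=(x,e^{is}\zeta)$, with generator $Y=(0,i\zeta)$. For
$\e\in\R$ and $V\in TS^n$ we set
\begin{equation}\label{def-g}
g_\e(V,V)=\abs{V-\e\,\alpha(V)\,Y}^2,\qquad\text{where }
\alpha=(x_1+x_0^2x_2)\,dx_0 .
\end{equation}
Since $\alpha(Y)=0$, the map $V\mapsto V-\e\alpha(V)Y$ is unipotent. Thus $g_\e$
is a real analytic metric, and it has the same volume form as the round metric
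$g_0$. On $S^3$ it reads $dx_0^2+dx_1^2+\abs{d\zeta-i\e x_1\zeta\,dx_0}^2$.

\begin{theorem}\label{th-analytic}
Let $n\geq3$ and $\e\neq0$.
\begin{enumerate}[(i)]
\item The spherical harmonics which only depend on $x_0$ are eigenfunctions of
$\Delta_{g_\e}$, and $(S^n,g_\e)$ has maximal eigenfunction growth.
\item For this metric we have $\abs{\Cc_z}=0$ for every $z\in S^n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th-smooth}
Every closed connected surface has a $C^\infty$ metric with maximal eigenfunction
growth and only countably many closed geodesics. In particular $\Cc_z$ is
countable for every $z$.
\end{theorem}

\begin{theorem}\label{th-revolution}
There are real analytic metrics on $S^2$ with maximal eigenfunction growth and
without any non-zero Killing field.
\end{theorem}

In Proposition \ref{prop-source} we borrow from the way Royer \cite{royer10,royer13}, following
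\cite{castella,bony}, analyses the Helmholtz equation with a source $S_h$
concentrated at scale $h=\lambda^{-1}$ on a submanifold $\Gamma$. The resolvent is
replaced by a \emph{partial solution}, which in our setting is
\begin{equation}\label{partial}
\frac ih\int_0^\infty\chi(t)\,e^{-\frac{it}h(-h^2\Delta-1)}S_h\,dt
\end{equation}
with $\chi$ compactly supported. This wave lives on the rays which leave $\Gamma$
orthogonally, and its intensity obeys a Liouville equation. In \cite{royer13} the
rays which return orthogonally to $\Gamma$ are assumed to be negligible. Here
$\Gamma$ is a point and we arrange the opposite: the emitted rays stay on a
compact Lagrangian manifold and keep coming back. The successive returns add up
when the phases agree and the Liouville equation has a stationary solution on this
manifold. No individual ray has to be closed for that.

For $n\geq3$ this can be realized with an exact solution. We twist the geodesics
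issued from a point, as in \cite[Appendix C]{besse} and \cite{gs}, by a change of
connection of the type used in \cite{schueth} for isospectral problems.

In dimension two the argument of \cite{sz16b} excludes such a twist. Instead we
build an invariant torus with irrational flow whose caustic has a corner, so that
an arc of its rays goes through one point. The torus carries quasimodes, and the
main difficulty is to get true eigenfunctions without destroying the corner. We
perturb the metric by a very weak grating of period half a wavelength. It does not
change the return map of the torus, but it moves the quasi-eigenvalue. An argument
of Hassell \cite{hassell} (see also \cite{gh} for invariant tori) then shows that
some true eigenvalue moves at a comparable speed. The grating is so selective that
the corresponding eigenfunctions overlap the quasimode. They therefore overlap the
wave \eqref{partial} emitted by the corner, and this forces them to be large.
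Baire's theorem concludes.

Theorem \ref{th-analytic} is proved in Section \ref{sec-sphere}. We construct the
torus in Section \ref{sec-torus} and prove Theorem \ref{th-smooth} in Section
\ref{sec-modes}. Section \ref{sec-revolution}, which is independent of the others,
contains the proof of Theorem \ref{th-revolution}. The classical results on circle
diffeomorphisms and Lagrangian states that we need are stated in Appendix
\ref{sec-app}.

\section{Geodesics of the twisted sphere}\label{sec-sphere}

In this section we compute the geodesics of $g_\e$ issued from the axis
$F=S^n\cap\{\zeta=0\}$, and we use them to control $\Cc_z$ at every point. We
denote by $\phi^t$ the geodesic flow. The first lemma is essentially contained in
\cite{sz02}.

\begin{lemma}\label{lem-pole}
If $g$ is real analytic and $\abs{\Cc_z}>0$, there is $T>0$ such that
$\phi^T(v)=v$ for all $v\in S_zM$.
\end{lemma}

\begin{proof}
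Let $\Pc$ be the set of $(t,v)\in\,]0,\infty[\,\times S_zM$ with $\phi^t(v)=v$.
Given $(T,v_0)\in\Pc$, take an analytic hypersurface through $z$ transverse to
$v_0$. For $(t,v)$ near $(T,v_0)$, the point $\exp_z(tv)$ lies on it if and only
if $t=\tau(v)$, where $\tau$ is analytic on a connected neighborhood of $v_0$.
Countably many such graphs cover $\Pc$. For one of them the equality
$\phi^{\tau(v)}(v)=v$ holds on a set of positive measure, hence identically. Then
$\exp_z(\tau(v)v)=z$, and $d\tau=0$ by Gauss' lemma. So $\phi^T(v)=v$ on an open
subset of $S_zM$, and finally on the whole sphere.
\end{proof}

Let $z=(z_0,z_1,z_2,0)\in F$. At this point $g_\e=g_0$. For a unit vector
$v=(v_0,v_1,v_2,v_\zeta)$ at $z$, we denote by $\gamma_v$ the $g_\e$-geodesic and
by $c_v(t)=z\cos t+v\sin t$ the great circle with initial velocity $v$.

\begin{proposition}\label{prop-geod}
We have $\gamma_v(t)=e^{i\e\int_0^t\alpha(\dot c_v)}\cdot c_v(t)$. In particular
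\begin{equation}\label{holonomy}
\gamma_v(t+2\pi)=e^{i\e\Theta_z(v)}\cdot\gamma_v(t),
\end{equation}
where
\[
\Theta_z(v)=\pi(z_1v_0-z_0v_1)+\frac\pi4(z_0^2+v_0^2)(z_2v_0-z_0v_2).
\]
For every $z\in F$ the function $\Theta_z$ is not constant.
\end{proposition}

\begin{proof}
\stepp The dual norm of $g_\e$ is
\begin{equation}\label{cometric}
\abs\xi_\e^2=\abs{\xi+\e\,j\,\alpha}_0^2,\qquad j=\xi(Y).
\end{equation}
The function $j$ generates the circle action on $T^*S^n$, which preserves
$\abs\xi_0$, $\abs\xi_\e$ and $\innp\xi\alpha_0$. So the set $\{j=0\}$ is
invariant, and it contains $T_z^*S^n$. On this set the Hamiltonian field of
$\frac12\abs\xi_\e^2$ is that of $\frac12\abs\xi_0^2$ plus $\e\innp\xi\alpha_0$
times that of $j$. This gives the formula for $\gamma_v$. The value of
$\Theta_z(v)=\int_{c_v}\alpha$ follows by integrating trigonometric polynomials.

\stepp Since $k\geq1$, the vector $(v_0,v_1,v_2)$ ranges over the unit ball of
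$z^\perp\subset\R^d$. Let $p$ be the point $x_0=1$. If $z=\pm p$ we have
\begin{equation}\label{theta-p}
\Theta_{\pm p}(v)=\mp\pi\,(v_1+v_2/4),
\end{equation}
which is not constant. Otherwise $v_0$ is a non-zero linear form on $z^\perp$. Let
$l_i=z_iv_0-z_0v_i$. If $\Theta_z$ were constant, its cubic part would give
$l_2=0$ on $z^\perp$, and then its linear part would give $l_1=0$. For $1\leq i<d$
the form $l_i$ is the scalar product with $z_ie_0-z_0e_i$, and this vector belongs
to $z^\perp$. We would get $z=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-analytic}]
\stepp Let $u,\psi\in C^\infty(S^n)$ with $Yu=0$. By \eqref{cometric},
\[
\int_{S^n}\innp{du}{d\psi}_\e=\int_{S^n}\innp{du}{d\psi}_0
+\e\int_{S^n}\innp{du}\alpha_0\,Y\psi .
\]
The last integral vanishes, because $\innp{du}\alpha_0$ and the volume are
invariant under the circle action. Hence $\Delta_{g_\e}u=\Delta_{g_0}u$. This
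applies to the normalized zonal harmonic of degree $l$ with pole $p$. Its
eigenvalue is $l(l+n-1)$ and its value at $p$ is of order $l^{\frac{n-1}2}$. This
proves (i).

\stepp Assume that $\abs{\Cc_z}>0$. By Lemma \ref{lem-pole}, the geodesics through
$z$ have a common period $T$. We first suppose that $z\in F$. Then
$\gamma_v(T)=z$ implies $c_v(T)=z$, so $T=2\pi N$ with $N\geq1$. By
\eqref{holonomy} we have $e^{iN\e\Theta_z(v)}=1$ whenever $v_\zeta\neq0$. By
continuity $\Theta_z$ is constant, which contradicts Proposition \ref{prop-geod}.

\stepp Now suppose that $z\notin F$. There are $v\in S_pS^n$ and $t_0$ with
$\gamma_v(t_0)=z$, and necessarily $v_\zeta\neq0$. As $\gamma_v$ is $T$-periodic,
we get again $T=2\pi N$ and $e^{iN\e\Theta_p(v)}=1$. By \eqref{theta-p} the
critical points of $\Theta_p$ on $S_pS^n$ lie in $\{v_\zeta=0\}$. So there is a
variation $\dot v$ of $v$ with $d\Theta_p(\dot v)=1$. Let $J$ be the corresponding
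Jacobi field along $\gamma_v$, which is normal to $\gamma_v$. Differentiating the
$N$-th iterate of \eqref{holonomy} we obtain
\begin{equation}\label{shear}
J(t_0+T)-J(t_0)=N\e\,Y(z).
\end{equation}
In particular $Y(z)$ is normal to $\gamma_v$. Let $I$ be the Jacobi field with
$I(t_0)=0$ and $I'(t_0)=Y(z)$. It comes from a family of unit speed geodesics
through $z$, so it is $T$-periodic. The Wronskian $g_\e(I',J)-g_\e(I,J')$ takes
the same value at $t_0$ and at $t_0+T$. With \eqref{shear} this gives
$N\e\,g_\e(Y(z),Y(z))=0$. This is impossible since $z\notin F$.
\end{proof}

Note that the first return map at $p$ is $v\mapsto e^{i\e\Theta_p(v)}\cdot v$. It
preserves the surface measure and has infinite order, in contrast with the
two-dimensional case \cite{sz16b}.

\section{An invariant torus with a partial focus}\label{sec-torus}

In this section we define the space of metrics in which Theorem \ref{th-smooth}
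will hold, and we check that a generic element has countably many closed
geodesics. We set $\T=\R/2\pi\Z$.

Let $r\geq0$ be a smooth $\pi$-periodic function which vanishes on an open
interval $I\ni0$, with $\int_0^{2\pi}r=2\pi$. We set
\[
e(\varphi)=(\cos\varphi,\sin\varphi),\qquad
c(\varphi)=\int_0^\varphi r\,e,\qquad s(\varphi)=\int_0^\varphi r .
\]
The closed curve $c$ bounds a strictly convex body $K\subset\R^2$, whose oriented
support lines are the lines $c(\varphi)+\R e(\varphi)$. Those with $\varphi\in I$
all go through the corner $p=0$ of $K$. A point $z\notin K$ lies on exactly two
support lines:
\[
z=c(\varphi_\pm)+t_\pm e(\varphi_\pm),\qquad t_-<0<t_+,\qquad
0<\varphi_--\varphi_+<\pi .
\]
We define $x(z)\in\R$ and $\theta(z)\in\T$ by
$\theta\pm x=s(\varphi_\pm)+t_\pm$. The level sets of $x$ are the curves of the
classical string construction.

\begin{lemma}\label{lem-string}
The map $(x,\theta)$ is a diffeomorphism from $\R^2\setminus K$ onto
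$]0,\infty[\,\times\T$, and $\nabla(\theta\pm x)=e(\varphi_\pm)$. In these
coordinates the Euclidean metric has the form
\begin{equation}\label{def-gw}
(1+w)\left(dx^2+w^{-1}d\theta^2\right)
\end{equation}
for a smooth function $w>0$.
\end{lemma}

\begin{proof}
The map $(\varphi,t)\mapsto z=c(\varphi)+te(\varphi)$ has Jacobian $-t$, so
$\varphi_\pm$ and $t_\pm$ are smooth. Moreover
$\innp{e}{dz}=r\,d\varphi+dt=d(s+t)$, which gives the gradients. They are
independent unit vectors. Hence $\nabla x$ and $\nabla\theta$ are non-zero and
orthogonal, and $\abs{\nabla x}^2+\abs{\nabla\theta}^2=1$. This is \eqref{def-gw}
with $w=\abs{\nabla\theta}^2/\abs{\nabla x}^2$. Next, $2x(z)$ is the perimeter of
the convex hull of $K\cup\{z\}$ minus that of $K$. So $x$ is a proper submersion
onto $]0,\infty[$, and its level sets are circles around $K$. On each of them
$\theta$ is a local diffeomorphism of degree one.
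\end{proof}

Let $\ell=5\pi/2$. We glue two copies of $K\cup\{x<\ell\}$ by the map
$(x,\theta)\mapsto(\ell-x,\theta)$. The result is a sphere $K\cup Z\cup K'$, where
$Z=\,]0,\ell[\,\times\T$ and $K'$ is the second copy of $K$. We remove a small
disc from the interior of $K'$ and replace it with the interior $\Omega$ of a
compact surface with one boundary circle. Every closed connected surface $M$ is
obtained in this way. We denote by $\Ac$ the set of smooth metrics on $M$ such
that
\begin{enumerate}[a.]
\item outside $\Omega\cup\{1<x<\ell-1\}$ the metric is the Euclidean one;
\item on $Z$ it has the form \eqref{def-gw} for some smooth $w>0$;
\item on $Z_0=\{2\leq x\leq3\}$ the function $w$ only depends on $x$, and $w'>0$.
\end{enumerate}
With the $C^\infty$ topology and the coordinates $(w,g|_\Omega)$, this is a
non-empty open subset of an affine Fr\'echet space.

Over $Z$ the dual norm is given by
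\begin{equation}\label{dual}
\abs{\xi\,dx+\eta\,d\theta}^2=\frac{\xi^2+w\eta^2}{1+w}.
\end{equation}
Let $\Lambda\subset T^*M$ be the closure of the union of the graphs of
$d\theta\pm dx$ over $Z$. Near $\partial K$ it is the cylinder
$\{(c(\varphi)+te(\varphi),e(\varphi))\}$, and similarly near $\partial K'$. So
$\Lambda$ is a smooth Lagrangian torus which does not depend on $g\in\Ac$. By
\eqref{dual} it lies in the unit cosphere bundle of every $g\in\Ac$, hence the
geodesic vector field $X$ is tangent to it.

The rays of $\Lambda$ go back and forth between $\partial K$ and $\partial K'$.
Along them $\theta$ increases, and on the graph of $d\theta\pm dx$ we have
\begin{equation}\label{rays}
\dot x=\pm\frac1{1+w},\qquad\frac{d\theta}{dx}=\pm w .
\end{equation}
Let $f_g$ be the first return map to the circle $\{x=1\}$ of the first graph,
lifted to $\R$ by following $\theta$. Its rotation number depends continuously on
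$g$, and it goes to infinity when $w$ is increased on $\{4\leq x\leq5\}$. So we
can fix a Diophantine number $\varrho$ such that
\[
\Gc=\{g\in\Ac:\ f_g\text{ has rotation number }\varrho\}
\]
is not empty. This set is closed in $\Ac$, hence completely metrizable.

\begin{lemma}\label{lem-linear}
Let $g\in\Gc$.
\begin{enumerate}[(i)]
\item The flow on $\Lambda$ has no periodic orbit and preserves a smooth positive
probability density $\nu$. For any $a\in C^\infty(\Lambda)$ there is
$a'\in C^\infty(\Lambda)$ such that $Xa'=a-\int a\,d\nu$.
\item There is a linear form $\tau_g$ on the tangent space $T_g\Ac$, positive on
non-zero variations $\delta w\geq0$, with the following property. Any finite
dimensional subspace of $\ker\tau_g$ is tangent at $g$ to a smooth family of
metrics in $\Gc$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{th-circle}(i), $f_g$ is the rotation of angle $\varrho$ in a
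suitable coordinate. Using Fourier series, we see that the return time is smoothly
cohomologous to a constant. Thus $X$ is smoothly conjugate to a constant
Diophantine vector field on $\T^2$. Fourier series on $\T^2$ then give (i).

In the same coordinate, let $\tau_g(\delta g)$ be the mean value of the variation
of $f_g$ in the direction $\delta g$. Its sign is given by \eqref{rays}. For a
finite dimensional affine family in $\Ac$ through $g$, Theorem \ref{th-circle}(ii)
provides a smooth function of the parameters whose zeros belong to $\Gc$ and whose
differential at $g$ is $\tau_g$. We add to the given subspace one vector outside
$\ker\tau_g$, and we apply the implicit function theorem.
\end{proof}

The next proof is the usual transversality argument for closed geodesics (see
\cite{anosov}). We have to make sure that it can be run inside $\Gc$.

\begin{proposition}\label{prop-countable}
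The metrics with countably many closed geodesics form a residual subset of $\Gc$.
\end{proposition}

\begin{proof}
\stepp We identify all the unit cosphere bundles by scaling, and we fix a distance
on $S^*M$. For an integer $L\geq1$, let $\Pc_L(g)$ be the compact set of
$(\rho,T)\in S^*M\times[1/L,L]$ such that $\phi^T(\rho)=\rho$ and
$\operatorname{dist}(\phi^t(\rho),\rho)\geq1/L$ for $t\in[T/3,2T/3]$. For such a
pair $T$ is the least period. Every closed geodesic appears in some $\Pc_L(g)$.
Let $\mathcal O_L$ be the set of $g\in\Gc$ such that the map
$(\rho,T)\mapsto(\rho,\phi^T(\rho))$ is transverse to the diagonal at all the
points of $\Pc_L(g)$. This set is open, and for $g\in\mathcal O_L$ the set
$\Pc_L(g)$ only meets finitely many orbits. It is enough to prove that
$\mathcal O_L$ is dense.

\stepp Let $g\in\Gc$ and $(\rho,T)\in\Pc_L(g)$, and let $\gamma$ be the
corresponding geodesic. It is not contained in the Euclidean part of $M$. Nor is
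it contained in $Z_0$, which is a surface of revolution whose parallels have
strictly decreasing length. Since $\gamma$ has finitely many self-intersections,
it contains a short arc without multiple points in
$\Omega\cup\{1<x<2\}\cup\{3<x<\ell-1\}$.

Let $\psi$ be supported near this arc and vanish on $\gamma$. If the arc lies in
$\Omega$ we use $\psi$ as a conformal variation of $g$. Otherwise we take
$\delta w=\psi$. The Hamiltonian varies by $\psi q$, where $q$ does not vanish on
the orbit above the arc. This is clear in the first case. In the second one,
\eqref{dual} shows that $q$ is a positive multiple of $\eta^2-\xi^2$. On $S^*M$
this only vanishes on $\Lambda$ and on its time reversal, which contain no
periodic orbit.

The normal displacement of the geodesic solves $J''+\kappa J=-q\,\partial_n\psi$,
where $\kappa$ is the curvature. The right-hand side is an arbitrary test function
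on the arc, so $(J,J')$ can take any value at time $T$. Adding a multiple of some
$\delta w\geq0$ supported away from $\gamma$, we can moreover assume that the
variation is in $\ker\tau_g$.

\stepp By compactness, finitely many such variations are enough for all the points
of $\Pc_L(g)$. Let $(g_s)$ be the family given by Lemma \ref{lem-linear}(ii). The
map $(s,\rho,T)\mapsto(\rho,\phi_{g_s}^T(\rho))$ is transverse to the diagonal for
small $s$ and $(\rho,T)$ in a neighborhood of $\Pc_L(g)$. This neighborhood
contains $\Pc_L(g_s)$ when $s$ is small. By Sard's theorem,
$g_s\in\mathcal O_L$ for almost every small $s$.
\end{proof}

\section{The wave emitted by the corner and the true eigenfunctions}
\label{sec-modes}

Until the last proof of this section we fix $g\in\Gc$, and the constants may
depend on $g$. We write $\Delta=\Delta_g$, and $\nr\cdot$ for the norm of
$L^2(M,g)$. The parameter $h$ goes to $0$ among the inverses of odd integers.

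The cycle $\{x=\mathrm{const}\}$ of $\Lambda$ has action $2\pi$ and Maslov index
$0$. The cycle which goes from $\partial K$ to $\partial K'$ and back at constant
$\theta$ has action $2\ell=5\pi$ and index $2$. So the conditions \eqref{BS} hold,
and we can use the space $\Ic$ of Lagrangian states on $\Lambda$ and the principal
symbol $\sigma:\Ic\to C^\infty(\Lambda)$ of Appendix \ref{sec-app}. Over $Z$ the
phases are $\theta\pm x$. We begin with the classical construction of quasimodes
\cite{cdv,lazutkin}.

\begin{lemma}\label{lem-quasimode}
There are $v\in\Ic$ with $\sigma(v)=1$ and a real number $\mu=h^{-2}+O(1)$ such
that $(\Delta+\mu)v=O(h^\infty)$. Every $f\in\Ic$ can be written
\begin{equation}\label{division}
f=c_f\,v+h(\Delta+\mu)f'+O(h^\infty),\qquad f'\in\Ic,\quad
c_f=\int_\Lambda\sigma(f)\,d\nu+O(h).
\end{equation}
\end{lemma}

\begin{proof}
We start with $\mu_1=h^{-2}$ and any $v_1\in\Ic$ of symbol $1$. Assume that
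$h(\Delta+\mu_j)v_j=h^jr_j$ with $r_j\in\Ic$, which holds for $j=1$. By Lemma
\ref{lem-linear}(i) there are $f'\in\Ic$ and $c\in\C$ such that
$\sigma(r_j)+2iX\sigma(f')+c=0$. Then $v_{j+1}=v_j+h^jf'$ and
$\mu_{j+1}=\mu_j+h^{j-1}c$ satisfy the assumption at rank $j+1$. We take
asymptotic sums. The imaginary part of $\mu$ is $O(h^\infty)$ because $\Delta$ is
symmetric, and we discard it. The same equation on symbols gives \eqref{division}
modulo $h\Ic$, and we iterate.
\end{proof}

Let $u=u_h$ be a family of functions, defined along some sequence $h\to0$, such
that
\begin{equation}\label{hyp-u}
\nr u+\nr{(\Delta+h^{-2})u}=O(1).
\end{equation}
Then \eqref{division} gives
\begin{equation}\label{overlap}
\forall f\in\Ic,\qquad
\innp fu=\Big(\int_\Lambda\sigma(f)\,d\nu\Big)\innp vu+O(h).
\end{equation}
So all the waves carried by $\Lambda$ measure the same quantity $\innp vu$. We
apply this to the partial solution for a source located at the corner.

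\begin{proposition}\label{prop-source}
Assume that $u$ satisfies \eqref{hyp-u}, and that $-\Delta u=Eu$ in
$K\cup\{x<1\}$ for some real $E=E_h$. Then
\[
\abs{\innp vu}\leq Ch^{\frac12}\nr u_{L^\infty}+O(h).
\]
\end{proposition}

\begin{proof}
Let $\hat S\in C_0^\infty(\R^2)$ be non-negative, supported in the cone
$\{te(\varphi):t>0,\ \varphi\in I\}$, and positive at $e(0)$. On $\R^2$ we set
$S_h(z)=h^{-1/2}S(z/h)$ and
\[
S_h^t(z)=e^{-\frac{it}h(-h^2\Delta-1)}S_h(z)
=\frac{h^{-1/2}}{(2\pi)^2}\int_{\R^2}
e^{\frac ih(\innp z\xi-t(\abs\xi^2-1))}\hat S(\xi)\,d\xi .
\]
Let $\chi_0$ be a cut-off function supported in $K\cup\{x<1\}$ and equal to $1$
near $p$. If $t_0>0$ is small and $0\leq t\leq t_0$, then $S_h^t$ and its
derivatives are $O(h^\infty)$ on the support of $1-\chi_0$. We take a non-zero
$\chi_1\in C_0^\infty(]0,t_0[)$ with $\chi_1\geq0$, and we set
\[
f=\frac ih\,\chi_0\int_0^\infty\chi_1(t)S_h^t\,dt .
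\]
The phase is stationary in $(t,\xi)$ when $\abs\xi=1$ and $z=2t\xi$. This critical
point is non-degenerate, and the critical value is $\abs z$. On the cone we have
$\abs z=\theta+x$, since $c$ and $s$ vanish on $I$. By the stationary phase
theorem, $f=a\,e^{i(\theta+x)/h}+O(h^\infty)$, where $a$ is a classical amplitude
compactly supported in $Z$. Its leading term is not identically zero and has
constant argument. Thus $f\in\Ic$ and $\int\sigma(f)\,d\nu\neq0$.

On the other hand, $G(t)=\innp{\chi_0S_h^t}u$ satisfies
$G'=\frac ih(1-h^2E)G+O(h^\infty)$. Hence
\[
\abs{G(t)}\leq\abs{G(0)}+O(h^\infty)
\leq h^{\frac32}\nr S_{L^1}\nr u_{L^\infty}+O(h^\infty).
\]
So $\abs{\innp fu}\leq Ch^{1/2}\nr u_{L^\infty}+O(h^\infty)$, and we conclude with
\eqref{overlap}.
\end{proof}

It remains to produce eigenfunctions for which $\innp vu$ is not small. Near $Z_0$
we have $v=e^{i\theta/h}\big(a_+e^{ix/h}+a_-e^{-ix/h}\big)$. Since $\sigma(v)=1$,
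the leading terms $a_\pm^0$ of the amplitudes do not vanish, and
$a_+^0\overline{a_-^0}$ has a constant argument $\omega$. We fix a non-zero
$\chi\in C_0^\infty(]2,3[)$ with $\chi\geq0$. The grating is
\[
\beta(x)=\frac h2\,\frac d{dx}\Big(\chi(x)\sin\big(\tfrac{2x}h+\omega\big)\Big)
=\chi(x)\cos\big(\tfrac{2x}h+\omega\big)+O(h).
\]
Let $g_t$ be the metric obtained by replacing $w$ with $w_t=w+t\beta$. We take
$0\leq t\leq h^N$ with $N\geq4$, so that $g_t-g=O(h)$ in $C^{N-1}$. For small $h$
we have $g_t\in\Ac$. Since $\int\beta=0$, \eqref{rays} shows that $f_{g_t}=f_g$.
Therefore $g_t\in\Gc$.

The derivative with respect to $t$ of
$\int_M(\abs{du}^2_{g_t}-E\abs u^2)\,d\mathrm{vol}_{g_t}$ is
\begin{equation}\label{def-D}
\Dc_{t,E}(u)=\frac12\int_{Z_0}\beta\Big(
w_t^{-\frac12}\big(\abs{\partial_\theta u}^2-E\abs u^2\big)
-w_t^{-\frac32}\big(\abs{\partial_xu}^2-E\abs u^2\big)\Big)dx\,d\theta .
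\end{equation}
On $Z_0$ we have $h^2(\abs{\partial_\theta v}^2-\mu\abs v^2)=O(h)$ and
\[
h^2\big(\abs{\partial_xv}^2-\mu\abs v^2\big)
=-4\abs{a_+^0a_-^0}\cos\big(\tfrac{2x}h+\omega\big)+O(h).
\]
Consequently
\begin{equation}\label{c0}
h^2\Dc_{0,\mu}(v)=c_0+O(h),\qquad
c_0=\int_{Z_0}\chi\,w^{-\frac32}\abs{a_+^0a_-^0}\,dx\,d\theta>0 .
\end{equation}

\begin{proposition}\label{prop-fast}
Let $N\geq4$. For $h$ small enough there are $t\in[0,h^N]$ and an eigenvalue $E$
of $-\Delta_{g_t}$, with $\abs{E-\mu}\leq1$, such that every normalized
eigenfunction $u$ for $E$ satisfies $h^2\Dc_{t,E}(u)\geq c_0/2$.
\end{proposition}

\begin{proof}
\stepp We first follow the quasimode. Let $B=-\partial_t\Delta_{g_t}|_{t=0}$. Then
$h^2B$ is a semiclassical differential operator supported in $Z_0$, whose
coefficients are sums of classical amplitudes multiplied by $e^{\pm2ix/h}$. So
$h^2Bv=f+f_1$, where $f\in\Ic$ and $f_1$ is a sum of two WKB terms with phases
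$\theta\pm3x$. By \eqref{dual} these phases have gradients of norm greater than
$1$. Dividing order by order, we get $f_1=h^2(\Delta+\mu)f_1'+O(h^\infty)$ with
$f_1'$ of the same form as $f_1$. With \eqref{division} and
$\dot v=h^{-1}f'+f_1'$ we obtain
\[
Bv=\dot\mu\,v+(\Delta+\mu)\dot v+O(h^\infty),\qquad\dot\mu=h^{-2}c_f .
\]
Taking the inner product with $v$ gives
\[
\dot\mu\nr v^2=\innp{Bv}v+O(h^\infty)=\Dc_{0,\mu}(v)+O(h^\infty).
\]
So we can assume that $\dot\mu$ is real, and $h^2\dot\mu=c_0+O(h)$ by \eqref{c0}.
Since $\nr v_{H^2}=O(h^{-2})$ and $\nr{\dot v}_{H^2}=O(h^{-3})$, Taylor's formula
yields
\[
\nr{(\Delta_{g_t}+\mu+t\dot\mu)(v+t\dot v)}=O(t^2h^{-3})+O(h^\infty).
\]
Thus for every $t\in[0,h^N]$ the operator $-\Delta_{g_t}$ has an eigenvalue at
distance at most $\delta=O(h^{2N-3})$ from $\mu+t\dot\mu$.

\stepp The family $g_t$ is analytic in $t$. So the eigenvalues can be arranged in
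analytic branches $E(t)$, with analytic orthonormal eigenfunctions \cite{kato}. We
have $\abs{E'(t)}\leq CE(t)$. Hence a branch which comes within $\delta$ of
$\mu+t\dot\mu$ stays in $[\mu-1,\mu+1]$ for all $t\in[0,h^N]$. By Weyl's law there
are $O(h^{-2})$ such branches. Outside a finite set of values of $t$, they only
meet branches with which they coincide identically. At these times we have
$E'(t)=\Dc_{t,E(t)}(u)$ for every normalized $u$ in the eigenspace.

Assume that the conclusion fails. Then all these branches satisfy
$E'\leq c_0h^{-2}/2$, so $\mu+t\dot\mu-E(t)$ increases at speed at least
$c_0h^{-2}/3$. Each branch spends a time $O(\delta h^2)$ within $\delta$ of
$\mu+t\dot\mu$. Summing over the branches we get $h^N=O(\delta)=O(h^{2N-3})$. This
is false for small $h$.
\end{proof}

The next lemma says that only the waves carried by $\Lambda$, and their
conjugates, are sensitive to the grating.

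\begin{lemma}\label{lem-grating}
Let $u$ be real-valued and satisfy \eqref{hyp-u}. If
$h^2\Dc_{0,h^{-2}}(u)\geq c_0/3$, then $\innp vu$ does not go to $0$.
\end{lemma}

\begin{proof}
\stepp On $Z_0$ we write $u=\sum_{m\in\Z}u_m(x)e^{im\theta}$. Let $b=\sqrt w$,
$s_m=1-h^2m^2$ and $q_m=b^{-1}+bs_m$. By \eqref{hyp-u} we have
\begin{equation}\label{ode}
h^2(b^{-1}u_m')'+q_mu_m=h^2r_m,\qquad\sum_m\nr{r_m}^2_{L^2(2,3)}=O(1).
\end{equation}
We introduce the real vector
\[
y_m=\Big(\abs{u_m}^2,\ \Re\big(hb^{-1}u_m'\overline{u_m}\big),\
\abs{hb^{-1}u_m'}^2\Big).
\]
Since $\nr u_{H^1}=O(h^{-1})$, we have $\sum_m\int_2^3\abs{y_m}=O(1)$. By
\eqref{def-D}, $h^2\Dc_{0,h^{-2}}(u)=\sum_md_m$ with
\[
d_m=\pi\int_2^3\beta\,\big((b^{-3}-b^{-1}s_m)\,y_{m,1}-b^{-1}y_{m,3}\big)\,dx .
\]
For $R_1\geq1$ we have
\[
\sum_{h\abs m>R_1}\abs{d_m}\leq CR_1^{-2}h^4\nr u_{H^2}^2\leq CR_1^{-2}.
\]
We fix $R_1$ so that this is at most $c_0/9$.

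\stepp Let $h\abs m\leq R_1$ with $s_m\neq0$. From \eqref{ode} we get
\[
hy_m'=A_my_m+O\big(h^2\abs{r_m}\abs{y_m}^{\frac12}\big),\qquad
A_m=\begin{pmatrix}0&2b&0\\-q_m&0&b\\0&-2q_m&0\end{pmatrix}.
\]
We compute
\[
\det(A_m\pm2i)=\pm8i\,(bq_m-1)=\pm8i\,b^2s_m .
\]
As $s_m$ does not depend on $x$, the matrix $(A_m\pm2i)^{-1}$ and its derivative
are $O(\abs{s_m}^{-1})$. Up to the remainder above,
\[
e^{\pm2ix/h}y_m=(A_m\pm2i)^{-1}\,h\big(e^{\pm2ix/h}y_m\big)'.
\]
Now $\beta$ is a combination of $e^{\pm2ix/h}$ with coefficients bounded in
$C_0^\infty(]2,3[)$. One integration by parts gives
\[
\abs{d_m}\leq\frac{Ch}{\abs{s_m}}\int_2^3\big(\abs{y_m}+\abs{r_m}^2\big)
\leq\frac C{\big|\abs m-h^{-1}\big|}\int_2^3\big(\abs{y_m}+\abs{r_m}^2\big).
\]
So for $R_2$ large enough, the terms with $h\abs m\leq R_1$ and
$\big|\abs m-h^{-1}\big|>R_2$ contribute at most $c_0/9$.

\stepp The remaining terms are in bounded number and contribute at least $c_0/9$.
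Recall that $u_{-m}=\overline{u_m}$. After extracting a subsequence, there is a
fixed $j\in\Z$ such that $\int_2^3\abs{y_m}$ is bounded from below for
$m=h^{-1}+j$. For this $m$ we have $s_m=O(h)$, so \eqref{ode} gives
$h^2u_m''+u_m=O(h)$ in $L^2(2,3)$. The functions
\[
z_\pm=e^{\mp ix/h}(u_m\mp ihu_m')
\]
are then bounded in $H^1(2,3)$. After another extraction they converge in
$L^2(2,3)$, and at least one limit is not zero. We have
$2u_m=z_+e^{ix/h}+z_-e^{-ix/h}$. By the Riemann--Lebesgue lemma, there are a sign
and $\psi\in C_0^\infty(]2,3[)$ such that
\[
f=\psi(x)\,e^{ij\theta}\,e^{i(\theta\pm x)/h}\in\Ic
\]
satisfies $\innp fu\not\to0$. The conclusion follows from \eqref{overlap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-smooth}]
\stepp For integers $j,L\geq1$, let $\Uc_{j,L}$ be the set of $g\in\Gc$ which have
an eigenvalue $\lambda^2>L$ all of whose real normalized eigenfunctions satisfy
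$\nr u_{L^\infty}>\lambda^{1/2}/j$. This set is open. Indeed, when metrics
converge to $g$, their eigenvalues of a given rank converge. The corresponding
normalized eigenfunctions converge uniformly, up to extraction, to normalized
eigenfunctions of $g$.

\stepp Let $g\in\Gc$. For each $N\geq4$ we choose $h=h_N\leq1/N$ so small that
Proposition \ref{prop-fast} applies and that $\nr{g_t-g}_{C^{N-1}}\leq1/N$ for
$t\leq h^N$. We obtain metrics $g^{(N)}\in\Gc$ which converge to $g$, and
eigenvalues $E_N=h^{-2}+O(1)$. Let $u$ be a real normalized eigenfunction for
$E_N$ with the smallest possible $L^\infty$ norm.

By elliptic regularity $\nr u_{H^2}=O(h^{-2})$. Since $t\leq h^4$, we get
$\nr{(\Delta_g-\Delta_{g^{(N)}})u}=O(h)$. So $u$ satisfies \eqref{hyp-u}. In the
same way $\Dc_{t,E_N}(u)=\Dc_{0,h^{-2}}(u)+O(1)$, and Lemma \ref{lem-grating}
applies for large $N$. The metrics $g$ and $g^{(N)}$ agree outside $Z_0$, so
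Proposition \ref{prop-source} applies too. Together they give
\[
\limsup_{N\to\infty}\,h_N^{\frac12}\nr u_{L^\infty}>0 .
\]
This proves that, for some $j$, the metric $g$ belongs to the closed set
$\mathcal F_j=\bigcap_L\overline{\Uc_{j,L}}$.

\stepp Thus the sets $\mathcal F_j$ cover $\Gc$. By Baire's theorem one of them
has a non-empty interior $\mathcal V$. For this $j$, every
$\Uc_{j,L}\cap\mathcal V$ is open and dense in $\mathcal V$. Using Baire's theorem
again, and Proposition \ref{prop-countable}, we find a metric in
$\bigcap_L\Uc_{j,L}$ with countably many closed geodesics. It has maximal
eigenfunction growth.
\end{proof}

\section{Analytic surfaces without symmetry}\label{sec-revolution}

Let $(r,\theta)$ be polar coordinates around a point $p$ of the round sphere
$(S^2,g_0)$. We set $Y=\partial_\theta$ and $D=-iY$. Given an analytic function
$b\geq0$ on $S^2$ and $t\in[1,2]$, we now denote by $g_t$ the analytic metric with
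dual norm $\abs\xi_0^2+(b+t)\,\xi(Y)^2$, that is
\begin{equation}\label{def-gt}
g_t=dr^2+\big(\sin^{-2}r+b+t\big)^{-1}d\theta^2 .
\end{equation}
Multiplication by $\rho_t=(1+(b+t)\sin^2r)^{-1/4}$ is unitary from $L^2(g_t)$ to
$L^2(g_0)$. It conjugates $-\Delta_{g_t}$ to $H_t+V_t$, where
\[
H_t=-\Delta_{g_0}+D(b+t)D
\]
and the function $V_t=-\rho_t^{-1}H_t\rho_t$ is uniformly bounded. Let $e_{l,m}$,
$\abs m\leq l$, be the usual orthonormal spherical harmonics, with eigenvalue
$\mu_l=l(l+1)$ and $De_{l,m}=me_{l,m}$. We have $H_te_{k,0}=\mu_ke_{k,0}$. As in
\cite{hassell}, the point is to bound the number of eigenvalues near $\mu_k$. We
use the spectral averaging of random Schr\"odinger operators (see \cite{ch}).

\begin{proposition}\label{prop-wegner}
Let $R\geq1$, and let $n_{k,R}(t)$ be the number of eigenvalues of $-\Delta_{g_t}$
in $[\mu_k-R,\mu_k+R]$, with multiplicities. Then $\int_1^2n_{k,R}(t)\,dt$ is
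bounded as $k\to\infty$.
\end{proposition}

\begin{proof}
\stepp By the min-max principle, and after increasing $R$, it is enough to count
the eigenvalues of $H_t$ in $J=[\mu_k-R,\mu_k+R]$. Let $E_i(t)$ and
$\varphi_i(t)$ be analytic branches of eigenvalues and orthonormal eigenfunctions
of $H_t$. We claim that for all $\psi\in L^2(g_0)$,
\begin{equation}\label{averaging}
\int_1^2\sum_{E_i(t)\in J}\abs{\innp{D\varphi_i(t)}\psi}^2dt\leq2R\nr\psi^2 .
\end{equation}
We have $E_i'=\nr{D\varphi_i}^2$. So constant branches do not contribute, and the
others are increasing. Assume that $E_i(t)=E_j(t')$ with $i\neq j$. Then
$D\varphi_i(t)$ and $D\varphi_j(t')$ are orthogonal. If $t\neq t'$ this follows
from $H_t-H_{t'}=(t-t')D^2$. If $t=t'$ it follows by differentiating
$\innp{H_t\varphi_i}{\varphi_j}=0$. We now use $E=E_i(t)$ as the variable on each
branch. The left-hand side of \eqref{averaging} becomes
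\[
\int_J\sum_i\frac{\abs{\innp{D\varphi_i}\psi}^2}{\nr{D\varphi_i}^2}\,dE,
\]
where the sum is over the branches which take the value $E$. Bessel's inequality
proves the claim.

\stepp Let
$M_{l,m}=\int_1^2\sum_{E_i(t)\in J}\abs{\innp{\varphi_i}{e_{l,m}}}^2dt$. We have
$M_{k,0}\leq1$, and \eqref{averaging} gives $M_{l,m}\leq2R/m^2$ for $m\neq0$. The
eigenvalue equation reads
\[
(E_i-\mu_l)\innp{\varphi_i}{e_{l,m}}
=m\innp{D\varphi_i}{be_{l,m}}+mt\innp{D\varphi_i}{e_{l,m}} .
\]
For $l\neq k$, $E_i\in J$ and large $k$ we have
$\abs{E_i-\mu_l}\geq k\abs{l-k}/2$. So \eqref{averaging} also gives
$M_{l,m}\leq CRm^2k^{-2}(l-k)^{-2}$. For $m\neq0$ we deduce that
\[
\sum_{l\neq k}M_{l,m}\leq CR\sum_{j\geq1}
\min\Big(\frac1{m^2},\frac{m^2}{k^2j^2}\Big)\leq\frac{CR}k,
\]
and this sum vanishes for $m=0$. Therefore
$\sum_{\abs m\leq l\leq2k}M_{l,m}\leq CR$. Finally, since
$H_t\geq-\Delta_{g_0}$, at least half of the mass of $\varphi_i(t)$ is carried by
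the degrees $l\leq2k$ when $E_i(t)\in J$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-revolution}]
\stepp By Fatou's lemma, for almost every $t$ we have
$\liminf_kn_{k,R}(t)<\infty$ for all integers $R$. We fix such a $t$, and an
orthonormal basis $(u_j)$ of eigenfunctions of $g_t$. The function
$v_k=\rho_t^{-1}e_{k,0}$ is normalized in $L^2(g_t)$. It satisfies
$\nr{(\Delta_{g_t}+\mu_k)v_k}\leq C$ and $\abs{v_k(p)}\geq c\sqrt k$. By the
Cauchy--Schwarz inequality and \eqref{cluster},
\[
\Big(\sum_{|\lambda_j^2-\mu_k|>R}\abs{\innp{v_k}{u_j}u_j(p)}\Big)^2
\leq C\sum_{|\lambda_j^2-\mu_k|>R}\frac{\abs{u_j(p)}^2}{(\lambda_j^2-\mu_k)^2}
\leq C\Big(\frac k{R^2}+\frac1k\Big).
\]
For $R$ and $k$ large enough we obtain
$\sum_{|\lambda_j^2-\mu_k|\leq R}\abs{u_j(p)}\geq c\sqrt k/2$. This sum has a
bounded number of terms for infinitely many $k$. So $g_t$ has maximal
eigenfunction growth.

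\stepp It remains to choose $b$. On a connected surface with a non-zero Killing
field, the curvature $\kappa$ satisfies
$d\kappa\wedge d\abs{\nabla\kappa}^2=0$ everywhere. This fails at the origin for
the metric $e^{-x^3(1+y)/3}(dx^2+dy^2)$, whose curvature is $x+xy$ up to terms of
order four. In geodesic parallel coordinates centered at $(r,\theta)=(\pi/2,0)$,
this metric reads $dr^2+G\,d\theta^2$. We scale $\theta$ so that
$G(\pi/2,0)=1/3$. Then $G^{-1}-\sin^{-2}r-1$ equals $1$ at this point. We take for
$b$ the exponential of a polynomial on $\R^3$, chosen so that $b$ has the same
Taylor expansion there up to order four. By \eqref{def-gt}, the form
$d\kappa\wedge d\abs{\nabla\kappa}^2$ of $g_t$ is not zero for $t=1$, hence for
$t$ close to $1$. Almost every such $t$ gives the required metric.
\end{proof}

\appendix
\section{Short review of circle diffeomorphisms and Lagrangian states}
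\label{sec-app}

We identify orientation preserving diffeomorphisms of $\T$ with lifts to $\R$, and
we set $R_a(\theta)=\theta+a$. The rotation number of $f$ is $\lim f^j(0)/j$. A
number $\varrho$ is Diophantine if there are $c,A>0$ such that
$\operatorname{dist}(q\varrho,2\pi\Z)\geq cq^{-A}$ for all integers $q\geq1$.

\begin{theorem}\label{th-circle}
Let $\varrho$ be Diophantine.
\begin{enumerate}[(i)]
\item A $C^\infty$ diffeomorphism with rotation number $\varrho$ is $C^\infty$
conjugate to $R_\varrho$.
\item Let $(f_s)$ be a smooth family of $C^\infty$ diffeomorphisms, depending on
finitely many parameters, with $f_0=R_\varrho$. For small $s$ there are a real
number $\tau(s)$ and a diffeomorphism $k_s$, smooth in $s$, such that $\tau(0)=0$,
$k_0=\mathrm{Id}$ and
$f_s=R_{\tau(s)}\circ k_s\circ R_\varrho\circ k_s^{-1}$.
\end{enumerate}
\end{theorem}

The first statement is the theorem of Herman and Yoccoz \cite{herman,yoccoz}. The
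second is the normal form of Arnold, Moser and Herman (see \cite{herman,bost}).
Differentiating it, we see that $d\tau(0)$ is the mean value of
$\partial_sf_s|_{s=0}$.

Now let $\Lambda$ be a compact connected Lagrangian submanifold of $T^*M$
contained in $\{\abs\xi_g=1\}$. Assume that the geodesic vector field $X$
preserves a smooth positive density $\nu$ on $\Lambda$. Let $h\to0$ along values
such that
\begin{equation}\label{BS}
\frac1h\int_\gamma\xi\cdot dz-\frac\pi2\operatorname{ind}(\gamma)\in2\pi\Z
\end{equation}
for every cycle $\gamma$ of $\Lambda$, where $\operatorname{ind}$ is the Maslov
index. We fix a multivalued primitive $\Phi$ of $\xi\cdot dz$ on $\Lambda$. A
classical amplitude is a smooth function with an asymptotic expansion
$a^0+ha^1+\cdots$. We denote by $\Ic$ the set of images of classical amplitudes on
$\Lambda$ by Maslov's canonical operator, up to terms $O(h^\infty)$ in
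$C^\infty(M)$. The principal symbol $\sigma$ is the leading term of the amplitude.
The following properties can be found in \cite{mf,duistermaat}.
\begin{enumerate}[(i)]
\item The map $\sigma:\Ic\to C^\infty(\Lambda)$ is linear and onto, with kernel
$h\Ic$. For $f\in\Ic$ we have $\nr f_{L^2}^2=\int\abs{\sigma(f)}^2d\nu+O(h)$ and
$\nr f_{H^s}=O(h^{-s})$ for $s\geq0$.
\item If $f\in\Ic$, then $h(\Delta_g+h^{-2})f$ belongs to $\Ic$ and its symbol is
$2iX\sigma(f)$.
\item Assume that over a connected open set $\Lambda$ is a disjoint union of
graphs of $d\Phi_j$, the $\Phi_j$ being branches of $\Phi$. On compact subsets of
this set, the elements of $\Ic$ have the form
$\sum_ja_je^{i\Phi_j/h}+O(h^\infty)$ with classical amplitudes. Conversely, such a
sum belongs to $\Ic$ if the $a_j$ are compactly supported in this set. The leading
term $a_j^0$ is the value of $\sigma(f)$ on the $j$-th graph, multiplied by a
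fixed positive function and a constant of modulus one.
\end{enumerate}

\begin{thebibliography}{STZ11}

\bibitem[Ano82]{anosov} D.~V. Anosov, \emph{On generic properties of closed
geodesics}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[Bes78]{besse} A.~L. Besse, \emph{Manifolds all of whose geodesics are
closed}, Springer, 1978.

\bibitem[Bon09]{bony} J.-F. Bony, \emph{Mesures limites pour l'\'equation de
Helmholtz dans le cas non captif}, Ann. Fac. Sci. Toulouse Math. 18 (2009).

\bibitem[Bos86]{bost} J.-B. Bost, \emph{Tores invariants des syst\`emes dynamiques
hamiltoniens}, S\'eminaire Bourbaki, Ast\'erisque 133--134 (1986).

\bibitem[Cas05]{castella} F.~Castella, \emph{The radiation condition at infinity
for the high-frequency Helmholtz equation with source term: a wave-packet
approach}, J. Funct. Anal. 223 (2005).

\bibitem[CdV77]{cdv} Y.~Colin de Verdi\`ere, \emph{Quasi-modes sur les
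vari\'et\'es riemanniennes}, Invent. Math. 43 (1977).

\bibitem[CG19]{cg} Y.~Canzani and J.~Galkowski, \emph{On the growth of
eigenfunction averages: microlocalization and geometry}, Duke Math. J. 168 (2019).

\bibitem[CH94]{ch} J.-M. Combes and P.~D. Hislop, \emph{Localization for some
continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. 124 (1994).

\bibitem[Dui74]{duistermaat} J.~J. Duistermaat, \emph{Oscillatory integrals,
Lagrange immersions and unfolding of singularities}, Comm. Pure Appl. Math. 27
(1974).

\bibitem[Gal19]{galkowski} J.~Galkowski, \emph{Defect measures of eigenfunctions
with maximal $L^\infty$ growth}, Ann. Inst. Fourier 69 (2019).

\bibitem[GH22]{gh} S.~Gomes and A.~Hassell, \emph{Semiclassical scarring on tori
in KAM Hamiltonian systems}, J. Eur. Math. Soc. 24 (2022).

\bibitem[GS78]{gs} H.~Gluck and D.~Singer, \emph{Scattering of geodesic fields I},
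Ann. of Math. 108 (1978).

\bibitem[GZ20]{gz} S.~Gomes and S.~Zelditch, \emph{Self-focal points of ellipsoids
of dimension $\geq3$}, preprint, 2020.

\bibitem[Has10]{hassell} A.~Hassell, \emph{Ergodic billiards that are not quantum
unique ergodic}, with an appendix by A.~Hassell and L.~Hillairet, Ann. of Math.
171 (2010).

\bibitem[Her79]{herman} M.~R. Herman, \emph{Sur la conjugaison diff\'erentiable
des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem[H\"or68]{hormander} L.~H\"ormander, \emph{The spectral function of an
elliptic operator}, Acta Math. 121 (1968).

\bibitem[Kat76]{kato} T.~Kato, \emph{Perturbation theory for linear operators},
second edition, Springer, 1976.

\bibitem[Laz93]{lazutkin} V.~F. Lazutkin, \emph{KAM theory and semiclassical
approximations to eigenfunctions}, Springer, 1993.

\bibitem[MF81]{mf} V.~P. Maslov and M.~V. Fedoriuk, \emph{Semi-classical
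approximation in quantum mechanics}, Reidel, 1981.

\bibitem[Roy10]{royer10} J.~Royer, \emph{Semiclassical measure for the solution of
the dissipative Helmholtz equation}, J. Differential Equations 249 (2010).

\bibitem[Roy13]{royer13} J.~Royer, \emph{Semiclassical measure for the solution of
the Helmholtz equation with an unbounded source}, arXiv:1302.0811.

\bibitem[Sch01]{schueth} D.~Schueth, \emph{Isospectral metrics on five-dimensional
spheres}, J. Differential Geom. 58 (2001).

\bibitem[STZ11]{stz} C.~D. Sogge, J.~A. Toth and S.~Zelditch, \emph{About the
blowup of quasimodes on Riemannian manifolds}, J. Geom. Anal. 21 (2011).

\bibitem[SZ02]{sz02} C.~D. Sogge and S.~Zelditch, \emph{Riemannian manifolds with
maximal eigenfunction growth}, Duke Math. J. 114 (2002).

\bibitem[SZ16a]{sz16a} C.~D. Sogge and S.~Zelditch, \emph{Focal points and
sup-norms of eigenfunctions}, Rev. Mat. Iberoam. 32 (2016).

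\bibitem[SZ16b]{sz16b} C.~D. Sogge and S.~Zelditch, \emph{Focal points and
sup-norms of eigenfunctions II: the two-dimensional case}, Rev. Mat. Iberoam. 32
(2016).

\bibitem[Yoc84]{yoccoz} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des
diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition
diophantienne}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984).

\end{thebibliography}

\end{document}
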